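\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{exam}[theo]{Example}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}

\begin{document}
\title{The Geometric Maximum Traveling Salesman Problem\\ and the Number of Facets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study longest tours through $n$ points under a norm whose unit ball is a polytope with $f$ facets. Barvinok, Fekete, Johnson, Tamir, Woeginger, and Woodroofe found such tours in time $O(n^{f-2}\log n)$. For norms in the plane we achieve time $O(nf^4\log f)+2^{O(\sqrt f\log f)}$. In any dimension, and also for quasi-norms, we achieve $O(nf^4\log f)+2^{O(f)}$.

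Under the Satisfiability Hypothesis, these powers of $f$ in the exponent are optimal in every dimension $d\ge2$: the right power is $1/2$ for planar norms, and $1$ in all other cases.

We also prove a converse. Every non-polyhedral norm has a point set whose longest tours decide Hamiltonicity of grid graphs. For semialgebraic norms this gives a dichotomy: the problem is solvable in linear time if the norm is polyhedral, and is NP-hard otherwise.
\end{abstract}

\section{Introduction}

The {\em Maximum Traveling Salesman Problem} (Maximum TSP) asks for a cyclic order $c_1,\ldots,c_n$ of a set $C$ of {\em cities} whose total length is as large as possible. In a geometric instance the cities are points of $\R^d$, and the length is $\sum_i\|c_{i+1}-c_i\|$, with $c_{n+1}=c_1$. A norm is {\em polyhedral} if its unit ball is a polytope. In that case
\[
\|x\|=\max\{h\cdot x:\ h\in H\},
\]
where $H=-H$ has one vector for each of the $f$ facets. If the polytope contains the origin in its interior but need not be symmetric, the same formula defines a polyhedral {\em quasi-norm}.

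Barvinok, Fekete, Johnson, Tamir, Woeginger, and Woodroofe~\cite{B} solved the Maximum TSP in time $O(n^{f-2}\log n)$ for a fixed polyhedral norm, in time $O(n^{2f-2}\log n)$ for a fixed polyhedral quasi-norm, and in linear time for planar norms with $f=4$. They also proved NP-hardness for Euclidean distances in $\R^3$ and conjectured it for $\R^2$. Later, Mannens, Nederlof, Swennenhuis, and Szil\'agyi~\cite{MNSS}, building on Kowalik et al.~\cite{K}, solved the Connected Flow problem on graphs with a vertex cover of size $k$ in time $k^{O(k)}$ times a polynomial. Applied to the tunnel systems of~\cite{B}, this gives $2^{O(f\log f)}$ times a polynomial in the input length. We know of no better published dependence on $f$, even in the plane.

Our main result replaces $f$ by $\sqrt f$ in this exponent. Throughout, $H$ is part of the input of our algorithms, and the constants in their running times are absolute.

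\begin{theo}\label{th:plane}
For a polyhedral norm in $\R^2$ with $f$ facets, a longest tour through $n$ points can be constructed in time $O(nf^4\log f)+2^{O(\sqrt f\log f)}$.
\end{theo}

Without planarity or symmetry we obtain a single-exponential bound.

\begin{theo}\label{th:general}
For a polyhedral norm or quasi-norm with $f$ facets in any dimension, a longest tour through $n$ points can be constructed in time $O(nf^4\log f)+2^{O(f)}$.
\end{theo}

Thus the time is linear for fixed $f$. It stays polynomial up to $f=O(\log n)$ in general, and up to $f=O((\log n/\log\log n)^2)$ for planar norms. Both algorithms are deterministic and use the real number RAM model of~\cite{B}. On rational inputs, all numbers that occur have polynomial length.

To show that little more is possible, we use the {\em Satisfiability Hypothesis} of Stearns and Hunt~\cite{SH}: for no $\eps>0$ can satisfiability of CNF formulas of length $L$ be decided in time $O(2^{L^{1-\eps}})$. It is weaker than the Exponential Time Hypothesis, and has been proposed as a replacement now that refutations of the latter have been announced~\cite{MIT}.

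\begin{theo}\label{th:lower}
Assume the Satisfiability Hypothesis and let $\eps>0$. Even allowing a factor polynomial in the input length, the Maximum TSP cannot be solved in time
\begin{itemize}\itemsep=0pt
\item[(a)] $2^{O(f^{1/2-\eps})}$ for polyhedral norms in $\R^2$;
\item[(b)] $2^{O(f^{1-\eps})}$ for polyhedral norms in $\R^d$, for any fixed $d\ge3$;
\item[(c)] $2^{O(f^{1-\eps})}$ for polyhedral quasi-norms in $\R^2$.
\end{itemize}
\end{theo}

Finally, we show that the restriction to polyhedral norms is necessary. A {\em grid graph} is a finite induced subgraph of the square lattice. Hamiltonicity of grid graphs is NP-complete~\cite{IPS}, and is also the starting point of the reduction for $\R^3$ in~\cite{B}. Call a norm {\em semialgebraic} if its unit ball is defined by a Boolean combination of polynomial inequalities with rational coefficients.

\begin{theo}\label{th:converse}
Fix any norm on $\R^d$ that is not polyhedral.
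\begin{itemize}\itemsep=0pt
\item[(a)] There are points $c_v$ and numbers $\pi_v$, for $v\in\mathbb N^2$, such that a grid graph on $V\subset\mathbb N^2$ with $|V|\ge3$ is Hamiltonian if and only if $\{c_v:v\in V\}$ has a tour of length at least $2\sum_{v\in V}\pi_v$.
\item[(b)] If the norm is semialgebraic, the Maximum TSP for rational points is NP-hard.
\end{itemize}
\end{theo}

Part (b) contains the conjecture of~\cite{B} as a special case. Unless P$=$NP, it does not extend to all non-polyhedral norms (Example~\ref{ex}).

Section~\ref{sec:label} translates tours into labelings. Section~\ref{sec:general} reduces every instance to $O(f^9)$ cities and proves Theorem~\ref{th:general}. Section~\ref{sec:plane} proves Theorem~\ref{th:plane}, and Section~\ref{sec:hard} proves Theorems~\ref{th:converse} and~\ref{th:lower}. Section~\ref{sec:conc} lists what remains open.

\section{Tunnels, Labelings, and Prices}\label{sec:label}

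We use a directed form of the tunnel systems of~\cite{B}. There is a set $H$ of $f\ge2$ {\em tunnels}, and there are real {\em access distances} $\In(c,h)$ and $\Out(c,h)$. The distance from $c$ to $c'$ is $\max_h\{\Out(c,h)+\In(c',h)\}$. A polyhedral quasi-norm is the case $\In(c,h)=c\cdot h=-\Out(c,h)$. Since $d<f$, these numbers can be computed in time $O(f^2n)$.

A {\em labeling} $\lambda$ gives each city two labels $\alpha(c),\beta(c)\in H$. We regard $c$ as an arc from $\alpha(c)$ to $\beta(c)$, and call $(\alpha(c),\beta(c))$ its {\em type}. The {\em value} of $\lambda$ is $\sum_c\big(\In(c,\alpha(c))+\Out(c,\beta(c))\big)$, and its {\em excess} at $h$ is
\[
e_\lambda(h)=|\alpha^{-1}(h)|-|\beta^{-1}(h)|.
\]
A labeling is {\em feasible} if its excess is zero and its arcs connect all the tunnels it uses. Connectivity always ignores directions.

\begin{lemm}[cf.~\cite{B}]\label{le:euler}
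The maximum value of a feasible labeling is the maximum length of a tour. Optimal solutions can be converted into each other in time $O(fn)$.
\end{lemm}
\proof
Given a tour, label both ends of each edge with a tunnel that attains its length. This is a feasible labeling whose value is the tour length. Conversely, the arcs of a feasible labeling have an Euler tour. It orders the cities so that $\beta(c_i)=\alpha(c_{i+1})$, so the resulting tour has length at least the value.
\qed

A labeling is {\em priced} if for some $p:H\to\R$ every $\alpha(c)$ maximizes $\In(c,h)+p(h)$ and every $\beta(c)$ maximizes $\Out(c,h)-p(h)$. Adding prices in this way changes the value of any labeling $\lambda$ by $\sum_hp(h)e_\lambda(h)$. This gives the first of the following two facts. The second is duality for minimum cost flows.
\begin{itemize}\itemsep=0pt
\item[(P1)] If some labels of $\lambda$ are overwritten by those of a priced labeling and the excess is unchanged, then the value does not decrease. In particular, a priced labeling has maximum value among labelings with its excess.
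\item[(P2)] Finding a labeling of maximum value with prescribed excess is a minimum cost flow problem, and every such labeling is priced.
\end{itemize}

\section{An Algorithm for General Tunnel Systems}\label{sec:general}

Both of our algorithms begin by discarding almost all cities.

\begin{prop}\label{pr:kernel}
In time $O(nf^4\log f)$ one can find a subset of fewer than $16f^9$ cities such that any longest tour of the subset can be turned into a longest tour of $C$ in time $O(f^2n)$.
\end{prop}

It is enough to halve the number of cities within these time bounds whenever $n\ge16f^9$. Put
\[
M=n/(4f^7)\ge4f^2,\qquad r=\lfloor f^2M\rfloor.
\]

\subsection{Nearly Balanced Prices}

The first step uses a sum-of-squares potential, as in algorithms for market equilibria~\cite{DPSV}.

\begin{lemm}\label{le:balance}
A priced labeling $\mu$ with $\max_h|e_\mu(h)|\le M$ can be found in time $O(nf^4\log f)$.
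\end{lemm}
\proof
Start with $p=0$, and repeat the following round while $E=\max_h|e(h)|>M$. The excesses sum to zero, so sorting them reveals a nonempty proper subset $S\subset H$ with $e(g)-e(h)\ge E/f$ for all $g\in S$, $h\notin S$.

Lower all prices on $S$ at the same rate. Each $\alpha$-label in $S$ has a threshold at which it jumps to its best tunnel outside $S$. Each $\beta$-label outside $S$ has a threshold at which it jumps into $S$. All other labels stay optimal. Every jump transfers one unit of excess from $S$ to its complement, and there are $n+\sum_{h\in S}e(h)\ge n$ possible jumps. Perform the $J=\lfloor E/(4f)\rfloor$ earliest ones, breaking ties arbitrarily, and stop the prices at the last of their thresholds. The labeling is again priced. With linear-time selection, the round takes time $O(fn)$.

During the round, $e(g)-e(h)\ge E/(2f)$ for $g\in S$, $h\notin S$. So each jump lowers $\Phi=\sum_he(h)^2$ by at least $E/f-2\ge E/(2f)$. As $J\ge E/(8f)$, the round lowers $\Phi$ by at least $E^2/(16f^2)\ge\Phi/(16f^3)$. Initially $\Phi\le4n^2=64f^{14}M^2$, so there are $O(f^3\log f)$ rounds.
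\qed

\subsection{Discarding Cities}

The next lemma follows the proximity idea of~\cite{K,MNSS}, with a nearly balanced labeling in place of an optimal flow.

\begin{lemm}\label{le:near}
Let $\mu$ and $\lambda$ label the same set of at most $n$ cities. Suppose $\mu$ is priced, $\max_h|e_\mu(h)|\le M$, and $\lambda$ is feasible. In time $O(f^2n)$ one can find a feasible labeling, of value at least that of $\lambda$, that differs from $\mu$ on fewer than $r$ cities.
\end{lemm}
\proof
For each label on which $\lambda$ and $\mu$ differ, draw a {\em move}: from $\alpha_\lambda(c)$ to $\alpha_\mu(c)$, or from $\beta_\mu(c)$ to $\beta_\lambda(c)$. Overwriting the label transfers one unit of excess along its move. Hence the number of moves entering $h$ minus the number leaving it is $e_\mu(h)$. Call an ordered pair of tunnels {\em heavy} if it carries at least $4f$ moves.

Suppose the heavy pairs contain a directed cycle. Choose fewer than $f$ cities whose arcs form a spanning tree of the tunnels used by $\lambda$. A city has at most two moves, so we can greedily pick one move for each pair on the cycle, all belonging to distinct cities outside the tree. Overwrite these labels. The excess stays zero, and by (P1) the value does not decrease. Every changed arc keeps one end on the tree, so the labeling stays feasible. This step reduces the number of moves, so it occurs at most $2n$ times. It takes time $O(f^2)$ if cities are listed by type and moves by pair.

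When no heavy cycle remains, order $H$ so that all heavy pairs point forward. Each of the $f-1$ cuts of this order is crossed by at most $f^3$ backward moves, and hence by at most $f^3+fM/2$ forward moves. Every move crosses a cut, so there are at most $(f-1)fM<r$ moves.
\qed

\noindent{\bf Proof of Proposition~\ref{pr:kernel}: }
Take $\mu$ from Lemma~\ref{le:balance}. For each pair of types $(\theta,\theta')$, mark the $r$ cities of $\mu$-type $\theta$ that lose the least value when relabeled $\theta'$, or all of them if there are fewer. This marks $m\le f^6M$ cities in time $O(f^2n)$.

Remove directed cycles, including loops, from the $\mu$-arcs of the unmarked cities until none is left. This can be done on the $f\times f$ table of multiplicities. Let $D$ be the set of removed cities, and $C'=C\setminus D$. The remaining unmarked arcs are acyclic with total positive excess at most $fM/2+m$, so they split into at most that many paths. Therefore
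\[
|C'|\le m+(f-1)(fM/2+m)\le2f^7M=n/2 .
\]
Note that $\mu$ has zero excess on $D$, and each type occurring in $D$ has at least $r$ marked cities.

By Lemma~\ref{le:near}, some optimal labeling $\lambda$ of $C$ differs from $\mu$ on fewer than $r$ cities. Suppose it changes $c\in D$ from type $\theta$ to $\theta'$. One of the $r$ cities marked for $(\theta,\theta')$ is unchanged, and we may change that city instead of $c$. This preserves the multiset of arcs and does not lower the value. So we may assume that $\lambda=\mu$ on $D$. Every type in $D$ also occurs at an unchanged marked city, so $\lambda$ is feasible on $C'$. Hence the optimum for $C$ is at most the optimum for $C'$ plus the value of $\mu$ on $D$.

Conversely, apply Lemma~\ref{le:near} to an optimal labeling of $C'$ and the restriction of $\mu$ to $C'$. The result contains every type that occurs in $D$. Adding $D$ with its $\mu$-labels therefore gives a feasible labeling that attains this bound.
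\qed

\subsection{Solving the Remaining Instance}

Theorem~\ref{th:general} follows from Proposition~\ref{pr:kernel} and the next statement.

\begin{prop}\label{pr:single}
An optimal feasible labeling can be found in time $2^{O(f)}n^{O(1)}$.
\end{prop}
\proof
Add $2^i\eps$ to the $i$th access distance, with $\eps$ infinitesimal. At polynomial cost, this gives distinct labelings distinct values. Let $\lambda$ be the optimal feasible labeling. Guess the set $U$ of tunnels it uses, and discard the others. Let $S$ be a set of $|U|-1$ cities whose arcs form a spanning tree of $U$.

Any relabeling of $C\setminus S$ that preserves the excess keeps $\lambda$ feasible. By (P2), $\lambda$ is therefore priced on $C\setminus S$. Relabel $S$ according to the same prices. We get a priced labeling $\mu$ of $C$ that agrees with $\lambda$ outside $S$ and has $\sum_h|e_\mu(h)|\le4f$. There are $2^{O(f)}$ such excess vectors. We guess the right one, and recover $\mu$ as the unique best labeling with this excess.

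To find $S$ we use color coding~\cite{AYZ}. In time $2^{O(f)}n^{O(1)}$ one can list colorings of $C$ with $|U|-1$ colors such that one of them is injective on $S$. For each coloring, start from $\mu$ and grow a tree from a fixed tunnel. A step relabels a city of an unused color as an arc between a reached and an unreached tunnel, in either direction. The gain of a step does not depend on earlier steps. So it suffices to keep the best labeling for each triple of used colors, reached tunnels, and current excess. The excess has $L_1$ norm at most $8f$, so there are $2^{O(f)}$ triples. Every outcome that reaches all of $U$ with zero excess is feasible, and for the right guesses the best one is $\lambda$.
\qed

\section{A Subexponential Algorithm in the Plane}\label{sec:plane}

Now $H=-H$ is the vertex set of a convex polygon. By Proposition~\ref{pr:kernel}, Theorem~\ref{th:plane} follows from an algorithm with running time $(nf)^{O(\sqrt f)}$. We show that an optimal labeling is captured by a drawing of size $O(f)$ in the projective plane, however large $n$ is. We then search over the possible separators of this unknown drawing, a strategy used for other problems in~\cite{HCL,MP}.

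\subsection{Pointers and Conflicts}

For the analysis, rotate the cities by a small generic angle, so that
\begin{equation}\label{generic}
(a-b)\cdot(g-k)\ne0\qquad\text{for all cities $a\ne b$ and all $g\ne k$ in $H$.}
\end{equation}
There are finitely many labelings, so an optimal labeling $\lambda^*$ of the rotated instance is optimal for the original one. Fix $\lambda^*$ and a tour obtained from it by Lemma~\ref{le:euler}.

Call $\alpha(c)$ the {\em first pointer} of $c$ and $-\beta(c)$ its {\em second pointer}. A pointer $g$ at $c$ contributes $c\cdot g$ to the value, and the pointers at the two ends of a tour edge are opposite. For any cycle through the cities with opposite pointers on every edge, the contributions sum to at most the length of that cycle.

A pointer $g$ at $a$ and a pointer $k$ at $b\ne a$ are in {\em conflict} if $(a-b)\cdot(g-k)<0$, that is, if exchanging them raises the sum. A city is {\em plain} if its two pointers are equal, and {\em split} otherwise. The following lemma is a relative of the linear bounds for geometric graphs without parallel edges~\cite{V}.

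\begin{lemm}\label{le:conflict}
Plain cities have no conflicts. There are at most $18f$ split cities and at most $72f$ conflicts.
\end{lemm}
\proof
Suppose the first pointer of $a$ conflicts with the second pointer of $b$. Exchange them and reverse the part of the tour from $a$ to $b$. Every edge again has opposite pointers, contradicting optimality. So conflicts involve two first pointers or two second pointers. The pointer of a plain city is of both kinds, so it has no conflict.

Next suppose that four cities $a,a',b,b'$ occur in this cyclic order, and that the first pointers of $a,b$ conflict, as do those of $a',b'$. Cut the tour just before each of the four cities, into paths $T_a,T_{a'},T_b,T_{b'}$. After both exchanges, the cycle $T_aT_{b'}T_bT_{a'}$ has opposite pointers on every edge, again a contradiction. Thus the conflicts between first pointers form an outerplanar graph on the $s$ split cities. By symmetry, so do the conflicts between second pointers. Each of the two graphs is 3-colorable and has at most $2s$ edges. Hence there are at most $4s$ conflicts, and at least $s/9$ split cities are pairwise free of conflicts.

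Represent each of these cities by the chord of the polygon that joins its pointers. For two of them, $a$ and $b$, condition (\ref{generic}) gives $(a-b)\cdot g>(a-b)\cdot k$ whenever $g\neq k$ are pointers of $a$ and $b$, respectively. So their chords neither coincide nor cross. Therefore $s/9\le2f$.
\qed

\subsection{A Drawing in the Projective Plane}

For each $g\in H$ choose a direction $u_g$ with $u_g\cdot g>u_g\cdot k$ for all $k\ne g$ in $H$, and with $u_{-g}=-u_g$. Consider the lines through the cities in these directions. Choosing the directions generically, we ensure that no such line contains two cities, and that three of the lines can meet only at a city. Choose the vertical direction so that no $u_g$ and no line through two cities is vertical.

Let $P_g$ be the convex hull of the plain cities with pointer $g$. We draw the following {\em pieces of color $g$}:
\begin{itemize}\itemsep=0pt
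\item from each split city with a pointer $g$, the ray in direction $u_g$;
\item if $P_g\ne\emptyset$, the segment from its leftmost to its rightmost city, called its {\em spine}, and the ray in direction $u_g$ from its leftmost city.
\end{itemize}

\begin{lemm}\label{le:drawing}
The set $P_g$ meets only pieces of color $g$. There are $O(f)$ pieces, with $O(f)$ intersection points, and no point lies on pieces of three colors.
\end{lemm}
\proof
Let $g\ne k$ be pointers at cities $a\ne b$ that do not conflict. The linear function $x\mapsto(g-k)\cdot x$ is larger at $a$ than at $b$, increases along $u_g$, and decreases along $u_k$. So it strictly separates the rays from $a$ and $b$ in these directions. Since plain cities have no conflicts, it also separates $P_g$ from $P_k$ and from every ray of color $k$.

Thus rays of different colors meet only at a common city or because of a conflict. Rays of one color are disjoint, and each meets the spine of that color at most once. The counts follow from Lemma~\ref{le:conflict}, and the last claim from the choice of directions.
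\qed

Take an axis-parallel square with all cities and intersection points in its interior. From every endpoint of a piece within the square, and from every intersection point, draw vertical walls up and down to the next piece or to the boundary. This cuts the square into $O(f)$ trapezoids, some of which may be triangles. Choose a {\em center} inside each trapezoid and join it to all vertices on its boundary. We get a triangulation $\mathcal T$ of size $O(f)$.

Fix a tiny generic vector $\delta$, and assign each city $c$ to the triangle that has $c+\delta$ in its interior. The closure of this triangle contains $c$.

Let $\Gamma$ be the graph whose nodes are the vertices, edges, and triangles of $\mathcal T$, two being adjacent if one contains the other. For each pair $\pm g$ add a node $\infty_g$, adjacent to the points where rays of colors $\pm g$ leave the square. The barycentric subdivision draws $\Gamma$ inside the square, and the rays continue without crossings to their points at infinity. So $\Gamma$ has $O(f)$ nodes and embeds in the projective plane.

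For each pair $\pm g$, let $\Gamma_g$ be the subgraph induced by the following nodes:
\begin{itemize}\itemsep=0pt
\item $\infty_g$, and the vertices and edges of $\mathcal T$ lying on pieces of color $\pm g$;
\item the centers of trapezoids whose top or bottom side lies on such a piece;
\item all triangles that have one of these vertices or centers as a corner.
\end{itemize}

\begin{lemm}\label{le:gamma}
Each $\Gamma_g$ is connected and contains the triangle of every city that uses tunnel $g$ or $-g$. Each node of $\Gamma$ lies in at most six of these subgraphs.
\end{lemm}
\proof
Every ray leads to $\infty_g$, every spine is attached to a ray, and a center is joined to the top and bottom of its trapezoid through triangles. So $\Gamma_g$ is connected. By Lemma~\ref{le:drawing}, a vertex or edge of $\mathcal T$ lies in at most two of the subgraphs. Hence a triangle lies in at most six.

Let $c$ have pointer $g$. If $c$ is split or is an end of a spine, then it lies on a piece of color $g$ and is a corner of its triangle. Otherwise, walk vertically from $c$ to an interior point of the spine of $P_g$. The walk stays in $P_g$. The spine does not enter the interior of the trapezoid containing the triangle of $c$, so the walk meets the top or bottom of that trapezoid. By Lemma~\ref{le:drawing}, this side lies on a piece of color $g$. So the center of the trapezoid is in $\Gamma_g$, and hence so is the triangle of $c$.
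\qed

\subsection{Decomposing an Optimal Labeling}

Call a subset of $C$ {\em simple} if it is cut out by at most four open half-planes. The simple sets are unaffected by rotating or translating $C$. They can be listed in polynomial time, because a half-plane cuts out a prefix of one of the $O(n^2)$ orders obtained by projecting $C$ to a line. Let $\mathcal F_w$ be the family of symmetric differences of at most $w$ simple sets. It has $n^{O(w)}$ members.

\begin{lemm}\label{le:decomp}
For some $w=O(\sqrt f)$ depending only on $f$, the set $C$ can be split recursively in two, down to single cities, so that every set $X$ that occurs has the following properties:
\begin{itemize}\itemsep=0pt
\item[(D1)] Under $\lambda^*$, at most $w$ tunnels are used both by $X$ and by $C\setminus X$.
\item[(D2)] $X\in\mathcal F_w$.
\end{itemize}
\end{lemm}
\proof
A projective-planar graph has no $K_7$ minor, and a graph with $\nu$ nodes and no $K_7$ minor has treewidth $O(\sqrt\nu)$~\cite{AST}. Take a rooted binary tree decomposition of $\Gamma$ with bags of size $O(\sqrt f)$, in which each triangle is attached to its own leaf, whose bag contains it.

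Consider a tree node with bag $Z$. Let $\mathcal R$ be the set of triangles attached in its subtree, and let $X$ be the set of their cities. Every connected subgraph of $\Gamma$ that contains a triangle in $\mathcal R$ and a triangle outside $\mathcal R$ meets $Z$. By Lemma~\ref{le:gamma}, at most $12|Z|$ tunnels are used by both $X$ and $C\setminus X$.

Call an edge of $\mathcal T$ a {\em border} if it separates a triangle in $\mathcal R$ from one outside $\mathcal R$. The border or one of its two triangles is in $Z$, so there are at most $3|Z|$ borders. Fix a generic point $o$ of the square. Whether $c\in X$ is determined by the parity of the number of borders crossed by the segment from $o$ to $c+\delta$. The cities whose segments cross a given border are cut out by three half-planes. So $X$ is the symmetric difference of at most $3|Z|$ simple sets and possibly $C$.

It remains to split the cities of a single triangle. Remove them one at a time from right to left. All resulting sets are simple, and by Lemma~\ref{le:gamma} they use at most 12 tunnels. Finally, omit all splits with an empty part.
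\qed

\subsection{The Dynamic Program}

A {\em state} $(X,Y,e,\Pi)$ consists of a nonempty $X\in\mathcal F_w$, a set $Y$ of at most $w+1$ tunnels, a vector $e\in\{-n,\ldots,n\}^H$ that vanishes outside $Y$, and a partition $\Pi$ of $Y$. There are $(nf)^{O(w)}$ states. A labeling of $X$ {\em realizes} the state if its excess is $e$ and, in the graph formed by $Y$ and its arcs, each block of $\Pi$ lies within one component and each component meets $Y$.

We process the sets $X$ in order of size, and store for each state the best labeling found that realizes it. For a single city we try all $f^2$ labelings. For larger $X$ we try all partitions of $X$ into $X_1,X_2\in\mathcal F_w$, and all unions of a stored labeling of $X_1$ with a stored labeling of $X_2$. We return the best labeling stored for a state with $X=C$, $|Y|=1$, and $e=0$. Any such labeling is feasible. The total time is $(nf)^{O(w)}$.

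To prove optimality, fix a tunnel $h_0$ used by $\lambda^*$. For each set $X$ of Lemma~\ref{le:decomp}, let $Y_X$ consist of $h_0$ and the tunnels in (D1). The excess and the components of $\lambda^*$ on $X$ define a state $(X,Y_X,e_X,\Pi_X)$. Since $\lambda^*$ is feasible, its restriction to $X$ realizes this state.

Suppose $X$ splits into $X_1$ and $X_2$, and let $\lambda_1,\lambda_2$ be any labelings realizing their states. We claim that $\lambda_1\cup\lambda_2$ realizes the state of $X$. Its excess is $e_{X_1}+e_{X_2}=e_X$. Put $Y'=Y_{X_1}\cup Y_{X_2}\supseteq Y_X$. A path of $\lambda^*$-arcs from $X$ between two tunnels of $Y'$ breaks into subpaths, each lying in one $X_i$ and having both ends in $Y_{X_i}$. These ends are also connected by $\lambda_i$. So tunnels of $Y'$ that are connected by $\lambda^*$ on $X$ are connected by $\lambda_1\cup\lambda_2$. In particular, each block of $\Pi_X$ is connected. Moreover, every component of $\lambda_1\cup\lambda_2$ meets $Y'$, and hence meets $Y_X$. This proves the claim.

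By induction, the labeling stored for the state of $X$ is at least as good as $\lambda^*$ on $X$. Taking $X=C$ proves Theorem~\ref{th:plane}.
\qed

\section{Hardness Results}\label{sec:hard}

\subsection{Non-Polyhedral Norms}

By a theorem of Klee~\cite{Klee}, a norm on $\R^d$ is polyhedral if all its restrictions to two-dimensional subspaces are. So a non-polyhedral norm has a planar unit circle with infinitely many extreme points. These accumulate from one side at some point $e$. Let $e'$ be the unit vector along the one-sided tangent at $e$, pointing to that side. Then the convex function $\varphi(\tau)=\|e+\tau e'\|-1$ satisfies
\begin{equation}\label{tangent}
\varphi(\tau)>0\ \text{ for }\tau>0,\qquad s(\tau):=\varphi(\tau)/\tau\to0\ \text{ as }\tau\downarrow0.
\end{equation}
The function $s$ is nondecreasing and at most $1$, and the right derivative of $\varphi$ satisfies $s(\tau)\le\varphi'(\tau)\le2s(2\tau)$. Write $(x,y)$ for $xe'+ye$. For $x,y>0$ we have
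\[
\|(x,y)\|=y+\psi(x,y),\qquad\text{where }\psi(x,y)=y\,\varphi(x/y).
\]
Choose $1=t_0>t_1>\cdots$ such that $t_{r+1}\le t_r/100$ and $s_{r+1}\le s_r/100$, where $s_r=s(t_r)$.

Number the vertices $(p,q)$ of the quadrant $\mathbb N^2$ as $1,2,\ldots$, taking the layers $p+q=0,1,2,\ldots$ in turn and reversing direction from each layer to the next. The {\em class} of a vertex is the parity of its layer.

\begin{lemm}\label{le:grid}
There are points $c_i$ and numbers $\pi_i$ such that, for all $l<i$, the slack
\[
\sigma(i,l)=\pi_i+\pi_l-\|c_i-c_l\|
\]
is zero if $i$ and $l$ are adjacent in the grid, and is at least $s_{5i+3}/4$ otherwise.
\end{lemm}
\proof
Let $l^+$ be the later of the two neighbors of $l$ in the next layer. Given $i$, consider the earlier vertices of the opposite class. Let $k$ be the latest of them with $k^+>i$, and put $k=0$ if there is none. Let $j$ be the one with $j^+=i$, if it exists. If consecutive layers are numbered $v_0,\ldots,v_m$ and $w_0,\ldots,w_{m+1}$, then $v_a$ is adjacent to $w_{m-a}$ and $w_{m-a+1}$. It follows that the earlier neighbors of $i$ are exactly $k$ (if nonzero) and $j$ (if it exists), and that $k<j$.

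Put $z_0=(0,0)$ and $\eta_0=0$. For $i=1,2,\ldots$ we will choose $\tau_i\in[t_{5i+2},t_{5i-2}]$ and set
\[
\xi_i=\frac1{s(\tau_i)},\qquad \eta_i=s_{5i^+}\,\xi_i,\qquad
z_i=(x_i,y_i)=(1+\eta_i+\eta_k)\Big(\xi_i,\frac{\xi_i}{\tau_i}\Big)-z_k .
\]
Let $c_i=z_i$ for one class and $c_i=-z_i$ for the other, and let $\pi_i=y_i+\frac12+\eta_i$.

Whatever the choices, $\tau_{i+1}\le\tau_i/100$, $\xi_{i+1}\ge100\xi_i$, $\xi_i\ge1$, and $\eta_i\le10^{-6}$. By induction, the coordinates of $z_i$ lie between $0.9$ and $1.1$ times those of $(\xi_i,\xi_i/\tau_i)$. We claim that for $0\le l<l'<i$,
\begin{equation}\label{increment}
\tfrac12\,s(\tau_i/2)\,\xi_{l'}\ \le\ \psi(z_i+z_{l'})-\psi(z_i+z_l)\ \le\ 3\,s(4\tau_i)\,\xi_{l'} .
\end{equation}
On the segment from $z_i+z_l$ to $z_i+z_{l'}$, the ratio $\tau=x/y$ stays in $[\tau_i/2,2\tau_i]$. The direction $(u,v)=z_{l'}-z_l$ satisfies $0.8\xi_{l'}\le u\le1.1\xi_{l'}$ and $0\le\tau v\le0.03\xi_{l'}$. The derivative of $\psi$ in this direction is $\varphi'(\tau)(u-\tau v)+\varphi(\tau)v$, which lies between $\varphi'(\tau)(u-\tau v)$ and $\varphi'(\tau)u$. This proves (\ref{increment}).

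By construction $\psi(z_i+z_k)=1+\eta_i+\eta_k$. So for an earlier vertex $l$ of the opposite class,
\[
\sigma(i,l)=\eta_l-\eta_k-\big(\psi(z_i+z_l)-\psi(z_i+z_k)\big).
\]
This is zero for $l=k$. In the other cases we use (\ref{increment}), and the bound $\eta_k\le s_{5i+5}\xi_k$ for $k\ne0$.

\smallskip
{\bf (a) $l<k$:} Here $\sigma(i,l)\ge(\frac12s_{5i+3}-s_{5i+5})\xi_k\ge s_{5i+3}/4$.

\smallskip
{\bf (b) $l>k$ and $l\ne j$:} Here $l^+<i$, so
$\sigma(i,l)\ge(s_{5i-5}-s_{5i+5}-3s_{5i-3})\xi_l\ge s_{5i+3}/4$.

\smallskip
{\bf (c) $l=j$:} For $\tau_i=t_{5i-2}$ we get $\sigma(i,j)\le(s_{5i}-\frac12s_{5i-1})\xi_j<0$. For $\tau_i=t_{5i+2}$ we get $\sigma(i,j)\ge(s_{5i}-s_{5i+5}-3s_{5i+1})\xi_j>0$. By continuity we can choose $\tau_i$ so that $\sigma(i,j)=0$. If $j$ does not exist, take $\tau_i=t_{5i}$.

\smallskip
Finally let $l<i$ be in the class of $i$. The vector $z_i-z_l$ has positive coordinates. It arises from $z_i+z_k$, whose ratio $x/y$ is $\tau_i$, by subtracting $z_k+z_l$, whose ratio is larger. So both its ratio and its $y$-coordinate are smaller than those of $z_i+z_k$, and $\psi(z_i-z_l)\le1+\eta_i+\eta_k$. Hence $\sigma(i,l)\ge2y_l-\eta_k\ge1$.
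\qed

\noindent{\bf Proof of Theorem~\ref{th:converse}: }
The length of a tour through $\{c_v:v\in V\}$ is $2\sum_{v\in V}\pi_v$ minus the slacks of its edges. This proves (a).

For (b) we use standard facts on semialgebraic sets~\cite{BCR}. The existence of unit vectors $e,e'$ satisfying (\ref{tangent}) is a first-order statement, so we may take them algebraic. Then $s$ is semialgebraic, and its Puiseux expansion gives $s(\tau)=\Theta(\tau^q)$ on $(0,1]$ for some $q>0$. We may therefore take $t_r=\rho^r$ with a small rational constant $\rho$.

A connected grid graph with $\nu$ vertices can be translated into the first $N=O(\nu^2)$ vertices. Put $\gamma=s_{5N+3}/4$. For $i\le N$, the numbers $\gamma,\tau_i,\xi_i,\eta_i,x_i,y_i$ all lie between $2^{-O(N)}$ and $2^{O(N)}$. The norm can be evaluated to any number of bits in polynomial time, by bisection with the formula for the unit ball. Hence so can these numbers, when the $\tau_i$ are rational. The slack $\sigma(i,j)$ is $2^{O(N)}$-Lipschitz in $\tau_i$. So in case (c), bisection finds a rational $\tau_i$ with $|\sigma(i,j)|\le\gamma/(10N)$ in polynomial time. All other estimates hold for every choice of the $\tau_i$, so errors do not accumulate.

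Now round the $c_i$ and $\pi_i$ to rationals, changing each slack by at most $\gamma/(10N)$. A Hamiltonian cycle of the grid graph has total slack at most $\gamma/5$. Every other tour has total slack at least $4\gamma/5$.
\qed

\begin{exam}\label{ex}\rm
Let $H$ consist of $\pm(1,0)$ and the vectors $\pm(\tau,1-\tau^2)$ with $\tau=0$ or $\tau=2^{-2^r}$, $r\ge0$. This defines a non-polyhedral norm. For an integer vector $(x,y)$ with entries at most $2^b$ in absolute value, $\tau x+(1-\tau^2)y$ is monotone on $0\le\tau\le2^{-b-1}$. So a subset of $O(\log b)$ vectors of $H$ determines the norm of all such vectors. After clearing denominators, Proposition~\ref{pr:single} solves rational instances in polynomial time.
\end{exam}

\subsection{The Dependence on the Number of Facets}

We prove Theorem~\ref{th:lower} by polynomial reductions from CNF formulas of length $L$. They produce $f=O(L^2)$ in part (a), and $f=O(L)$ in parts (b) and (c).

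\medskip
\noindent{\bf (a) Norms in the plane.}
The reduction of de Berg et al.~\cite{dB}, based on~\cite{IPS}, gives a grid graph with $O(L^2)$ vertices that is Hamiltonian if and only if the formula is satisfiable. We may assume that it is connected. Apply the proof of Theorem~\ref{th:converse}(b) to the Euclidean norm $|\cdot|$. For each edge $uv$ of the graph, choose a rational $h$ with $|h|\le1$ and $h\cdot(c_u-c_v)\ge|c_u-c_v|-\gamma/(10N)$. Let $H$ consist of these vectors, the two coordinate vectors, and all their negatives. The resulting norm has $O(L^2)$ facets and is at most the Euclidean norm. A Hamiltonian cycle now has total slack at most $3\gamma/10$, and every other tour still has at least $4\gamma/5$.

\medskip
\noindent{\bf (b) Norms in $\R^3$.}
The standard reduction to directed Hamiltonicity gives a digraph with $O(L)$ arcs. Replacing each vertex by a path on four vertices gives an equivalent undirected bipartite graph with $O(L)$ edges. Number each side $1,\ldots,r$, put $M=6r^2$, and represent the two sides by
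\[
a_i=(i,0,M-i^2),\qquad b_j=(0,-j,j^2).
\]
For each edge $kl$ let $h_{kl}=(2k,2l,1)/(M+k^2+l^2)$. Let $H$ consist of these vectors, $(\frac1{2r},0,0)$, $(0,\frac1{2r},0)$, and all their negatives. Distances within one side are at most $1/2$, and
\[
h_{kl}\cdot(a_i-b_j)=1-\frac{(i-k)^2+(j-l)^2}{M+k^2+l^2}\in(0,1].
\]
So adjacent vertices have distance $1$ and all other pairs have smaller distance. A tour of length $2r$ exists if and only if the graph is Hamiltonian. For $d>3$, add the remaining coordinate vectors and their negatives to $H$.

\medskip
\noindent{\bf (c) Quasi-norms in the plane.}
We encode a subtour patching problem, in the spirit of Sarvanov's hardness result for product matrices (see~\cite{BDDVW}). Give each occurrence of a variable its own copy, link the copies by a cycle of implications, and negate copies as needed. We may then assume that each variable $x$ occurs twice positively, in clauses $K,K''$, and once negatively, in a clause $K'$. Treat the clauses as letters, and form the word
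\[
R\ K\ v_x\ R\ K'\ v'_x\ R\ K'',
\]
where the letter $R$ is common to all words and $v_x,v'_x$ occur nowhere else. Write the words on integer positions, separated by blanks. Let $I\subseteq\{1,\ldots,M\}$ be the set of occupied positions, where $M=O(L)$, and let $k$ be the number of distinct letters.

A {\em linking} is a set of disjoint pairs $\{i,i+1\}\subseteq I$ whose letter pairs form a spanning tree on the letters. In a linking, $v_x$ and $v'_x$ are leaves, so every clause is joined directly to $R$. If the pair $RK'$ in the word of $x$ is used, then $v_x$ and $v_x'$ must block both $RK$ and $RK''$. If it is not used, they can be attached without blocking either. Hence a linking exists if and only if the formula is satisfiable.

Let $\rho$ be a permutation of $I$ whose cycles are the position sets of the letters. If $\rho\kappa$ is a single cycle, then writing $\kappa$ as a product of transpositions takes at least $k-1$ of them. A cycle of $\kappa$ of length $\ell$ contributes at least $2(\ell-1)$ to $\sum_i|i-\kappa(i)|$. Consequently
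\begin{equation}\label{patch}
\sum_{i\in I}(i-\kappa(i))^2\ge2(k-1).
\end{equation}
Equality forces $|i-\kappa(i)|\le1$ for all $i$. It therefore holds exactly when $\kappa$ transposes the pairs of a linking, and every linking makes $\rho\kappa$ a single cycle.

We now work in the plane $x_0+x_1+x_2=0$, with indices modulo 3. Assume $M$ is large and put $\Lambda=M^6$. Let $Q_0,Q_1,Q_2$ be a triangle such that $Q_{j+1}-Q_j$ has $j$th coordinate $2\Lambda$ and other coordinates $-\Lambda$. The functional $\ell_j(x)=x_{j+1}-x_{j+2}$ vanishes on this vector, and any two of the $\ell_j$ are independent. Put $\rho_1=\rho$, and let $\rho_0,\rho_2$ be the identity. For each $j$ and each $i\in I$, define a city $c_{j,i}$ near $Q_j$ by
\[
\ell_{j-1}(c_{j,i}-Q_j)=i,\qquad \ell_j(c_{j,i}-Q_j)=-\rho_j(i).
\]
With $\omega_0=1$ and $\omega_1=\omega_2=2k$, define a quasi-norm with $O(M)$ facets by
\[
\|x\|=\max\Big\{x_j+\frac{\omega_j}{\Lambda}\Big(2m\,\ell_j(x)-\frac{m^2x_j}{2\Lambda}\Big):\ j\in\{0,1,2\},\ m\in\{0,\ldots,2M\}\Big\}.
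\]
A forward step $x=c_{j+1,i'}-c_{j,i}$ has length $2\Lambda+O(M^2)$, while any other step has length at most $\Lambda+O(M^2)$. So a longest tour makes only forward steps. For such a step $\ell_j(x)=i'+\rho_j(i)$, and
\[
\|x\|=x_j+\frac{\omega_j}{\Lambda}\Big(2i'^2+2\rho_j(i)^2-(i'-\rho_j(i))^2\Big)+O(M^4/\Lambda^2).
\]
Summing over the tour gives $A-P/\Lambda$ up to an error below $1/(4\Lambda)$. Here $A$ is a computable number independent of the tour, and $P=\sum\omega_j(i'-\rho_j(i))^2$ is an integer.

If $P\le2(k-1)$, then the steps with $j=1,2$ contribute nothing to $P$. The tour then runs
\[
c_{0,i}\to c_{1,\kappa(i)}\to c_{2,\rho\kappa(i)}\to c_{0,\rho\kappa(i)}
\]
for a permutation $\kappa$ such that $\rho\kappa$ is a single cycle. Every such $\kappa$ gives a tour, and its $P$ is the left side of (\ref{patch}). So a tour of length at least $A-(2k-\frac32)/\Lambda$ exists if and only if the formula is satisfiable. This completes the proof of Theorem~\ref{th:lower}.
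\qed

\section{Conclusion}\label{sec:conc}

Under the Satisfiability Hypothesis, the optimal dependence of the Maximum TSP on the number of facets is $2^{f^{1/2+o(1)}}$ for planar norms. It is $2^{f^{1+o(1)}}$ once either planarity or symmetry is given up. Among semialgebraic norms, the polyhedral ones are the only tractable ones unless P$=$NP.

Our lower bounds do not determine the factors $f^{o(1)}$ in these exponents. We do not know whether the factor $\log f$ in the exponent of Theorem~\ref{th:plane} can be removed, or whether the recent subexponential algorithms for Hamiltonicity~\cite{KKN} lead to a bound of $2^{o(f)}$ in Theorem~\ref{th:general}.

\end{document}
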